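# Gill's covering conjecture for alternating groups, with the optimal exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a product of irreducible characters of $A_n$ or $S_n$ contains every irreducible character once its degree is at least $|G|^{2+o(1)}$. The exponent 2 is optimal. Together with the theorem of Larsen and Tiep for groups of Lie type, this proves Gill's conjecture for all finite simple groups. The proof combines Sellke's use of the semigroup property with a new nonvanishing theorem for Kronecker coefficients.

## 1. Introduction

A character of a finite group *covers* if it contains every irreducible character. By analogy with a theorem of Rodgers and Saxl on conjugacy classes, Gill made the following conjecture (see [LiST, §1]).

**Conjecture.** There is an absolute constant $C$ with the following property. If $\chi_1,\dots,\chi_l$ are irreducible characters of a nonabelian finite simple group $G$ and $\prod\chi_i(1)\ge|G|^C$, then $\chi_1\cdots\chi_l$ covers.

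### Previous results

Liebeck, Shalev and Tiep [LiST] proved the conjecture for $\mathrm{PSL}_n(q)$ and $\mathrm{PSU}_n(q)$ with $q$ large in terms of $n$. Larsen and Tiep [LT] proved it for all simple groups of Lie type; see also [LaST].

The case of *equal* characters was proved for $S_n$ by Sellke [Se] and extended to $A_n$ in [LiST], with unspecified constants. Sellke also treated factors that come in close pairs sharing many row lengths. Kleshchev, Larsen and Tiep [KLT] proved growth for products of two characters of degree below $(1+\delta)^n$.

For arbitrary factors, the character bound of [MS] gives an exponent of order $\log n$. To my knowledge no constant exponent was known. The same applies to the weaker conjecture that any $Cn$ nontrivial irreducible characters of $A_n$ have a covering product [LiST, Conjecture 4].

### New results

**Theorem 1.** Fix $\varepsilon>0$ and let $n$ be sufficiently large. Let $\chi_1,\dots,\chi_l$ be irreducible characters of $G=A_n$ or $S_n$.

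- (a) If $\prod\chi_i(1)\ge|G|^{2+\varepsilon}$, then $\chi_1\cdots\chi_l$ covers.
- (b) If $l\le\log n/(\log\log n)^{3/2}$, then $\prod\chi_i(1)\ge|G|^{3/2+\varepsilon}$ suffices.
- (c) Neither $2$ nor $3/2$ can be lowered, the latter even for $l=3$.

**Corollary 2.** Gill's conjecture is true. Also, for large $n$, every product of at least $(2+\varepsilon)n$ nontrivial irreducible characters of $A_n$ covers.

The proof also gives a positivity criterion. Write $w(\lambda)=\max(\lambda_1,\lambda'_1)$.

**Theorem 3.** There is an absolute constant $C$ such that, for $n\ge2$ and $\lambda^1,\dots,\lambda^l\vdash n$, the product $\lambda^1\otimes\dots\otimes\lambda^l$ contains the trivial representation whenever
$$\prod_i w(\lambda^i)\le n^{l-1}(C\log n)^{-14l}.$$

Thus the Kronecker coefficient $g(\lambda,\mu,\nu)$ is positive if $w(\lambda)w(\mu)w(\nu)\le n^2/(C\log n)^{42}$. Almost all partitions have $w=O(\sqrt n\log n)$ [EL], so almost all Kronecker coefficients are positive. This answers a question in [Se]. For comparison, Slonim [Sl] recently obtained positivity, with asymptotics, when all three degrees are at least $\sqrt{n!}\,e^{-O(\sqrt n)}$. The recent proof of Saxl's conjecture [O] treats two staircases.

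### Method

Estimating the character sum term by term loses a factor $\log n$, already for powers of $(n-1,1)$. Sellke's key idea avoids this loss. The semigroup property transfers a covering of a smaller symmetric group to $S_n$, where it produces all constituents of a large power of the permutation representation.

We apply this idea to factors carrying a negligible share of the total logarithmic degree (Lemma 8). We can then restrict the other factors to $S_{n-o(n)}$ and pack them into a few induced modules. These are handled by the nonvanishing theorem of §3, which uses a fermionic tree expansion.

### Conventions and quoted results

We identify partitions with irreducible representations and write $f^\lambda$ for the degree. Put $(n)_m=n(n-1)\cdots(n-m+1)$.

If every irreducible occurs at least $M$ times in $V$, the same holds in $V\otimes U$ for any $U\ne0$. So we may always discard factors, or replace a subproduct by a subrepresentation.

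We use the following results, together with the tree formula stated in §3.

**(S) Semigroup property** [CHM, Se]. If $\bigotimes\lambda^i$ contains $\nu$ and $\bigotimes\mu^i$ contains $\xi$, then $\bigotimes(\lambda^i+\mu^i)$ contains $\nu+\xi$. Here partitions are added row by row.

**(MS)** [MS, Theorem B]. There is $c>0$ such that, for large $m$, every irreducible character $\chi$ of $S_m$ satisfies $|\chi(g)|\le\chi(1)^{1-c\log(m/f)/\log m}$, where $f=\max(1,\mathrm{fix}\,g)$. In particular, if $g$ moves $s$ points, then
$$|\chi(g)|/\chi(1)\le\chi(1)^{-cs/(m\log m)}.$$

**(LS)** [LS, Theorem 1.1]. For $g\in S_n$, define $e_j$ by letting $n^{e_1+\dots+e_j}$ be the number of points in cycles of length at most $j$, or 1 if there are none. Then $|\chi(g)|\le\chi(1)^{\sum e_j/j+o(1)}$, uniformly in $g$ and irreducible $\chi$. If $g$ has distinct cycle lengths, that number of points is at most $j^2$, so $|\chi(g)|\le\chi(1)^{o(1)}$.

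**(Sz) Szegő's composition theorem** [Sz]. Suppose $\sum_{m\le N}\binom Nm a_mz^m$ has no zero in $|z|<R$, and $\sum_{m\le N}\binom Nm b_mz^m$ has none in $|z|<R'$. Then $\sum_{m\le N}\binom Nm a_mb_mz^m$ has none in $|z|<RR'$.

## 2. Diagrams and weights

A *diagram* $D$ of size $n$ is a union of Young diagrams $\theta^1,\dots,\theta^s$ of total size $n$, no two sharing a row or column. These are its *components*. Put
$$S^D=\mathrm{Ind}^{S_n}(\theta^1\boxtimes\dots\boxtimes\theta^s),\qquad f^D=\dim S^D=\frac{n!}{\prod_{x\in D}h(x)},$$
where $h(x)$ is the hook length. Let $J=\lfloor\log_2n\rfloor+2$.

The *base* $b$ of a component $\theta$ is the least power of 2 that is at least $\sqrt{|\theta|}$. The *weight* of one of its rows or columns is the least power of 2 that is at least both $b$ and the length of that row or column. The row or column is *long* if its weight exceeds $b$, and *short* otherwise.

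A *block* is the set of all boxes with a given base $b$, row weight $\rho$ and column weight $\gamma$. There are at most $J^3$ blocks. For a block, and for each of its boxes, put
$$W=\max(\rho,\gamma),\qquad \omega=\begin{cases}b&\text{if }\rho,\gamma>b,\\ W&\text{otherwise.}\end{cases}$$
Note that $1\le W\le 2n$.

A *cell* is the intersection of a block with a set of the form (some rows) $\times$ (some columns). Order the boxes of $D$ by decreasing $W$, then by block, then by row, then by column. A *segment* is an interval in this order. Every segment is a disjoint union of at most $3J^3$ cells.

**Lemma 4.**

- (a) In each component, a block lies in the first $\omega$ rows and the first $\omega$ columns.
- (b) A block meets at most $4n/W$ rows, or at most $4n/W$ columns.
- (c) $\sum_{x\in D}\log(n/W(x))\ge\log f^D-4n$.

*Proof.* (a) A box lies in the first $\gamma$ rows and the first $\rho$ columns of its component. Also, a component has at most $b$ long rows and at most $b$ long columns.

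(b) If $W=\rho>b$, the rows involved have length greater than $W/2$. The case $W=\gamma>b$ is symmetric. If $W=b$, each component involved has at least $b^2/4$ boxes and contributes at most $b$ rows.

(c) Let $m(x)$ be the larger of the lengths of the row and column of $x$. Then $W(x)\le2\max(m(x),\sqrt{|\theta|})$ for $x\in\theta$. A hook length exceeds both its arm and its leg, and $a^a/a!\le e^a$. Hence $\sum_x\log(m(x)/h(x))\le2n$.

At most $y^2$ boxes of $\theta$ have $m(x)\le y$, so
$$\sum_{x\in\theta}\log^+\frac{\sqrt{|\theta|}}{m(x)}\le\int_0^\infty|\theta|e^{-2s}\,ds=|\theta|/2.$$
Thus $\sum_x\log(W(x)/h(x))\le4n$, and the hook formula gives (c). ∎

A *circuit* is a cyclic sequence of blocks $B_1,\bar B_1,\dots,B_k,\bar B_k$, with $k\ge2$ and a common base, such that

- $B_j$ and $\bar B_j$ have the same column weight;
- $\bar B_j$ and $B_{j+1}$ have the same row weight.

Let $\Omega$ be the product of $\sqrt\omega$ over its $2k$ members.

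**Lemma 5.** Let $j_0$ minimize $W(B_j)$. For every member $B$ of the circuit,
$$\Omega\le\prod_jW(B_j),\qquad \frac{\Omega}{\omega(B)}\le\prod_{j\ne j_0}W(B_j).$$

*Proof.* By homogeneity, divide all weights by the base. View the members as the edges of a $2k$-gon, alternately *plain* and *barred*. Each vertex $v$ carries the shared weight $x_v\ge1$ and is short if $x_v=1$. If $d(v)$ is the number of short neighbours of $v$, then
$$\Omega=\prod_vx_v^{d(v)/2}=\prod_{uv\text{ plain}}y_{uv},\qquad y_{uv}=x_u^{d(u)/2}x_v^{d(v)/2}.$$
We have $y_{uv}\le\max(x_u,x_v)=W(uv)$. This is clear if one end is short, and otherwise $d(u),d(v)\le1$. The first inequality follows.

For the second there are three cases.

1. *Some plain edge has two short ends.* Then $W(B_{j_0})=1\le\omega(B)$, and the first inequality suffices.
2. *Some barred edge has two long ends.* Let $uv$ be either adjacent plain edge, with $u$ on the barred edge. If $v$ is short, then $d(u)=1$. Otherwise $d(u)=0$ and $d(v)\le1$. In both cases $y_{uv}\le\sqrt{W(uv)}$. The two plain edges are distinct since $k\ge2$. Together they improve the first inequality by a factor of at least $W(B_{j_0})$.
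3. *Neither occurs.* The plain edges show that there are at least $k$ long vertices, and the barred edges show that there are at most $k$. So every edge has exactly one long end. Then $\omega(B)=W(B_j)$ for the plain edge $B_j$ at the long end of $B$, and the first inequality suffices. ∎

## 3. A nonvanishing theorem

**Theorem 6.** There is an absolute constant $C_0$ with the following property. Let $n=n_1+\dots+n_q$ with every $n_\tau\ge n/(2q)$. Let $D_1,\dots,D_l$ be diagrams of size $n$. Partition each $D_i$ into segments $D_{i,1},\dots,D_{i,q}$, listed in any order, with $|D_{i,\tau}|=n_\tau$. Let $W_{i,\tau}$ be the maximum of $W$ on $D_{i,\tau}$. Suppose that for every $\tau$,
$$\prod_iW_{i,\tau}\le\eta\,n^{l-1},\qquad\text{where }\eta=(C_0q^4J^{14})^{-l}.\tag{1}$$
Then the multiplicity $M$ of the trivial representation in $\bigotimes_iS^{D_i}$ satisfies
$$M\ge(6qJ^3)^{-ln}\,\frac{\prod_if^{D_i}}{n!}.$$

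Theorem 3 follows by taking $q=1$, since $W\le2w(\lambda)$ on a Young diagram $\lambda$.

For the proof, fix a partition $[n]=X_1\sqcup\dots\sqcup X_q$ with $|X_\tau|=n_\tau$. Write $\tau(j)=\tau$ for $j\in X_\tau$. Also fix a decomposition of each segment into at most $3J^3$ cells.

### Step 1. Matrix coefficients

Fix $i$ and temporarily omit it. The order on the boxes gives each bijection $T:[n]\to D$ a sign. Let $\mathrm{row}\,T$ be the basis tensor of $(\mathbb C^{\rm rows})^{\otimes n}$ recording the rows of $T(1),\dots,T(n)$. Define $\mathrm{col}\,T$ similarly, and put
$$Y=\sum_T\mathrm{sgn}(T)\,(\mathrm{row}\,T)(\mathrm{col}\,T)^*.$$

For a Young diagram, the image of $Y$ is the span of the polytabloids, which is $S^D$. The operator $YY^*$ commutes with $S_n$ and has trace $n!$. By Schur's lemma, $\|Y\|^2=n!/f^D$.

For a general diagram, $Y$ is an orthogonal direct sum over the ways of distributing $[n]$ among the components. Each summand is, up to sign, the tensor product of the operators for the components. So again $\operatorname{im}Y\cong S^D$ and $\|Y\|^2=n!/f^D$.

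Call $T$ *admissible* if $T(X_\tau)=D_\tau$ for all $\tau$. There are $N=\prod n_\tau!\ge n!/q^n$ admissible bijections. Let $Y_0$ be the part of the sum $Y$ over admissible $T$, and set
$$A=Y_0Y^*/N,\qquad \Phi(g)=\operatorname{tr}(g^{-1}A).$$
Specifying the cell containing each $T(j)$ writes $Y_0$ as a sum of at most $(3J^3)^n$ operators $PYQ$, with $P,Q$ coordinate projections. Hence $\|A\|\le(3qJ^3)^n/f^D$.

Now put $Z=\sum_{g\in S_n}\prod_i\Phi_i(g)$. The operator $\sum_g g^{-1}$ is $n!$ times the projection onto the invariants, and $A_i$ vanishes on $(\operatorname{im}Y_i)^\perp$. Therefore
$$|Z|\le n!\,M\prod_i\|A_i\|.$$
It remains to prove that $|Z|\ge2^{-n}$.

### Step 2. A generating polynomial

This step gives a noncentral version of the Stanley–Féray character formula [FS].

Take anticommuting variables $\psi_x,\bar\psi_x$ for $x\in\bigsqcup_iD_i$. Define a linear functional $\mathbb E$ on their exterior algebra by Wick's rule
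$$\mathbb E(\psi_{x_1}\bar\psi_{y_1}\cdots\psi_{x_k}\bar\psi_{y_k})=\det(\delta_{x_s,y_t})_{s,t},\tag{2}$$
and let it vanish on monomials with unequal numbers of $\psi$'s and $\bar\psi$'s.

For $B\subseteq D_i$, let $\Psi_B$ be the rows $\times$ columns matrix with entry $\psi_x$ at each $x\in B$ and zero elsewhere. Let $\bar\Psi_B$ be the corresponding columns $\times$ rows matrix of the $\bar\psi_x$. Put $M_{i,\tau}=\Psi_{D_{i,\tau}}\bar\Psi_{D_i}$.

Suppose $g$ moves $m_\tau$ points of $X_\tau$. Then
$$\Phi_i(g)\prod_\tau(n_\tau)_{m_\tau}=\mathbb E\prod_{(j_1\dots j_k)}\operatorname{tr}\big(M_{i,\tau(j_1)}\cdots M_{i,\tau(j_k)}\big),\tag{3}$$
where the product is over the nontrivial cycles of $g$.

To see this, note that $N\Phi_i(g)$ is the sum of $\mathrm{sgn}(T)\,\mathrm{sgn}(T')$ over admissible $T$ and bijections $T'$ such that each $T'(j)$ lies in the column of $T(j)$ and the row of $T(gj)$. At fixed points of $g$ this forces $T'(j)=T(j)$. Summing over these values gives the factor $\prod(n_\tau-m_\tau)!$. The remaining signed sum is the expansion of the right side of (3) by (2).

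Define
$$V(z)=\sum_{k\ge2}\frac1k\sum_{\tau_1,\dots,\tau_k}z_{\tau_1}\cdots z_{\tau_k}\prod_{i=1}^l\operatorname{tr}(M_{i,\tau_1}\cdots M_{i,\tau_k}),$$
$$F(z)=\mathbb E\,e^{V(z)}=\sum_{m}a_mz^m.$$
Since $\psi_x^2=0$, the polynomial $F$ has degree at most $n_\tau$ in $z_\tau$. Also $F(0)=1$. By (3) and the exponential formula for permutations without fixed points,
$$Z=\sum_ma_m\prod_\tau(n_\tau)_{m_\tau}^{\,1-l}.\tag{4}$$

Steps 3 and 4 prove that
$$F(z)\ne0\quad\text{whenever all }|z_\tau|\le\zeta:=2(10q/n)^{l-1}.\tag{5}$$

### Step 3. The tree formula and two norm bounds

Take $p$ copies $\psi^{v},\bar\psi^{v}$ of the variables, for $v\in[p]$, and let $V^{v}$ be the corresponding copies of $V$. For a real symmetric $p\times p$ matrix $u$ with unit diagonal, define $\mathbb E_u$ by (2), with $\psi^v_x$ and $\bar\psi^w_y$ pairing to $u_{vw}\delta_{x,y}$.

Write $\log\mathbb Ee^{sV}=\sum_{p\ge1}\kappa_ps^p/p!$. The Brydges–Kennedy tree formula [BK, AR] states that
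$$\kappa_p=\sum_{\mathcal T}\int\Big(\prod_{vw\in\mathcal T}\frac{\partial}{\partial u_{vw}}\Big)\mathbb E_u(V^{1}\cdots V^{p})\,d\mu_{\mathcal T}(u).\tag{6}$$
Here $\mathcal T$ runs over the trees on $[p]$, and each $\mu_{\mathcal T}$ is a probability measure on positive semidefinite matrices with unit diagonal.

For such a matrix, write $u_{vw}=\langle e_v,e_w\rangle$ with real unit vectors $e_v$. Following [OS], represent the variables on a fermionic Fock space by
$$\psi^v_x=\alpha(x\otimes e_v)+\beta^*(x\otimes e_v),\qquad \bar\psi^v_x=\alpha^*(x\otimes e_v)-\beta(x\otimes e_v),$$
where $\alpha,\beta$ are the annihilation operators of two orthogonal sets of modes. The operators $\psi^v_x,\bar\psi^w_y$ all anticommute, and $\mathbb E_u$ is the vacuum expectation. So $|\mathbb E_u(H)|\le\|H\|$ for every $H$. Matrices with operator entries carry the operator norm.

**(N1)** *If $B$ is a cell, then $\|\Psi^v_B\|,\|\bar\Psi^v_B\|\le3\sqrt{\omega(B)}$.*

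Let $\Gamma=(c_{st})$ be an $a\times a$ matrix whose entries satisfy the canonical anticommutation relations. Then
$$\Gamma\Gamma^*=a-\sum_{s,s'}e_{ss'}\otimes E_{s's},\qquad E_{s's}=\sum_tc^*_{s't}c_{st},$$
where the $e_{ss'}$ are matrix units. The $E_{s's}$ define a polynomial representation of $\mathfrak{gl}_a$. On $\mathbb C^a\otimes(\mathbb C^a)^{\otimes d}$, the operator $\sum e_{ss'}\otimes E_{s's}$ is a Jucys–Murphy element. Its eigenvalues are contents of boxes in the first $a$ rows, so they exceed $-a$. Thus $\|\Gamma\|\le\sqrt{2a}$.

Changing the signs of some entries preserves the relations. By averaging, the bound therefore persists when some entries are replaced by zero. Creation operators satisfy the same relations.

Now $\Psi_B^v$ is a direct sum over components. By Lemma 4(a), each summand is a sum of two such matrices with $a=\omega(B)$, after adjoining unused modes to fill the square. The same holds for $\bar\Psi^v_B$. Since $2\sqrt2<3$, (N1) follows.

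**(N2)** *Setting all entries outside a cell to zero multiplies the norm of an operator-valued matrix by at most $J$.*

This is the usual dyadic bound for triangular truncation. Restriction to a product set is contractive, so it suffices to restrict to $D_i$. Within a component $\theta$, position $(s,t)$ is a box exactly when $t-1<\theta_s$. Classify the boxes by the highest binary digit at which $t-1$ and $\theta_s$ differ. There are at most $J$ classes. Each class is a union of product sets with disjoint rows and disjoint columns, indexed by the component and the common higher digits. Restriction to such a union is contractive.

### Step 4. Bounding the tree expansion

Let all $|z_\tau|\le\zeta$. In each $V^v$, expand every $\Psi_{D_{i,\tau}}$ into cells and every $\bar\Psi_{D_i}$ into blocks.

A *label* at $v$ is a choice of $k=k_v\ge2$, of $\tau_1,\dots,\tau_k$, and of these cells and blocks. For given $k$ there are at most $q^k(3J^6)^{kl}$ labels. A label gives $l$ traces, each with $2k$ matrix *positions*. Their product vanishes unless the blocks in each trace form a circuit, so assume that they do.

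By (2), the derivative $\partial/\partial u_{vw}$ is a sum of *contractions*. A contraction chooses a position at $v$ and a position at $w$, one plain and one barred, belonging to the same block of the same $D_i$. It deletes the two variables and identifies their box indices. The resulting sign depends only on the positions.

Fix the tree, the labels and the contractions, and root the tree at 1. Suppose a nonroot vertex $v$ is contracted to its parent at a position with block $B$ in its $i$-th trace. Deleting that position opens the trace into a product of $2k_v-1$ matrices. The contraction truncates this product to the relevant cell and substitutes it into the parent's position.

Carry out these substitutions from the leaves upward. Up to sign and scalar coefficients, the term becomes $\mathbb E_u$ of the product of the unopened traces. All matrices involved have odd entries, so rotating a trace changes only its sign.

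For a nonroot vertex $v$, let $\Omega$ refer to its opened circuit, and put
$$\delta_v=J\,9^{k_v}\,\Omega/\omega(B).$$
By (N1), (N2) and induction, the matrix that $v$ substitutes has norm at most $3\sqrt{\omega(B)}\,\delta_v\prod_w\delta_w$, where $w$ runs over the vertices whose matrices are nested inside it. So we may treat every position as having norm $3\sqrt\omega$, provided we include one factor $\delta_v$ for each nonroot vertex.

Choose $j_0$ for the opened circuit as in Lemma 5. Then
$$\delta_v\le J\,9^{k}\prod_{j\ne j_0}W_{i,\tau_j}.$$

For each unopened trace at $v$, say the $i'$-th, use the same index $j_0$. The matrix in its $j_0$-th plain position, whether substituted or not, is supported in a block $B'$. By Lemma 4(b), after a rotation the trace has at most $4n/W(B')$ nonzero diagonal terms. By the first inequality of Lemma 5, this trace contributes at most
$$4n\cdot9^k\prod_{j\ne j_0}W_{i',\tau_j}.$$

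Multiply these bounds and use (1). A nonroot vertex contributes at most
$$\zeta^k\,J\,9^{kl}(4n)^{l-1}(\eta n^{l-1})^{k-1}\le(C_1qJ)^{kl}\eta^{k-1},$$
where $C_1$ is absolute; the powers of $n$ cancel. At the root we take any $j_0$ and obtain at most $4n$ times this bound.

Put $x_v=2k_vl$. By Cayley's formula, for $p\ge2$ the number of trees together with contractions is at most
$$\sum_{\mathcal T}\prod_vx_v^{\deg v}=\Big(\prod_vx_v\Big)\Big(\sum_vx_v\Big)^{p-2}\le p!\prod_ve^{2x_v}.$$
The last bound also holds for $p=1$. Summing over labels in (6) gives
$$\frac{|\kappa_p|}{p!}\le4n\Big(\sum_{k\ge2}\Lambda^k\eta^{k-1}\Big)^p,\qquad \Lambda=(C_2q^2J^7)^l,$$
with $C_2\ge1$ absolute.

Take $C_0=4C_2^2$. Then $\Lambda^2\eta\le1/4$, so $|\kappa_p|/p!\le4n\,2^{-p}$. The polynomial $\mathbb Ee^{sV}$ is therefore the exponential of a function analytic in $|s|<2$. Setting $s=1$ proves (5).

### Step 5. Conclusion

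The polynomial $\sum_{m\le d}z^m/m!$ has no zero in $|z|<d/5$. Indeed, there it differs from $e^z$ by at most $\frac14(e/5)^d<e^{-d/5}\le|e^z|$.

Apply (Sz) with $b_m=1/(d)_m$. For polynomials of degree at most $d$, the operation $z^m\mapsto z^m/(d)_m$ thus multiplies the zero-free radius by at least $d/5$.

Apply this operation $l-1$ times to each variable $z_\tau$ of $F$, with $d=n_\tau$ and the other variables held fixed. By (5), the resulting polynomial $\tilde F$ has no zero with all $|z_\tau|<2$.

The polynomial $\tilde F(s,\dots,s)$ has constant term 1, degree at most $n$, and no root of modulus below 2. By (4), $|Z|=|\tilde F(1,\dots,1)|\ge2^{-n}$. This proves Theorem 6. ∎

## 4. Few factors

From now on $\varepsilon\in(0,1]$ is fixed and $n$ is large.

**Proposition 7.** Let $D_1,\dots,D_l$ be diagrams of size $n$, with $l\le\log n/(\log\log n)^{3/2}$. Suppose that either

- $\prod f^{D_i}\ge n^{(2+\varepsilon)n}$, or
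- all $D_i$ are Young diagrams and $\prod f^{D_i}\ge n^{(3/2+\varepsilon)n}$.

Then every irreducible occurs at least $n^{n/2}$ times in $\bigotimes S^{D_i}$.

*Proof.* Let $q=\lceil\log n\rceil$ and $h=\lfloor n/q\rfloor$. For $j\in[q]$, let $a_i(j)$ be the value of $\log(2n/W)$ at box number $(j-1)h+1$ of $D_i$. These numbers lie in $[0,L]$, where $L=\log(2n)$ in the first case and $L=\log(2\sqrt n)$ in the second.

Since $W$ is nonincreasing along the order,
$$\sum_{x\in D_i}\log\frac{2n}{W(x)}\le h\sum_ja_i(j)+(h+q)L.$$
By Lemma 4(c), the mean of $a_i$ is at least $\frac1n\log f^{D_i}-O(1)$.

Two oppositely sorted sequences, each with range of length at most $L$, have a sum whose range has length at most $L$. So we can successively choose permutations $\pi_i$ of $[q]$ such that the sums $\sum_ia_i(\pi_i\tau)$ differ from one another by at most $L$. In both cases,
$$\sum_ia_i(\pi_i\tau)\ge(1+\varepsilon)\log n-O(l)\quad\text{for every }\tau.$$

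Choose $n_\tau\in\{h,h+1\}$ with sum $n$. Cut $D_i$ into consecutive segments so that segment number $\pi_i\tau$ has size $n_\tau$, and call that segment $D_{i,\tau}$. Segment number $j$ starts no earlier than box $(j-1)h+1$. Therefore
$$\prod_i(W_{i,\tau}/n)\le e^{O(l)}n^{-1-\varepsilon}.$$

Adjoin any $\nu\vdash n$ as one more diagram, cut into segments of sizes $n_\tau$. Its weights are at most $2n$. Since $l\log\log n=o(\log n)$, we have $\eta=n^{-o(1)}$, so (1) holds for these $l+1$ diagrams. By Theorem 6, $\nu$ occurs at least $n^{-o(n)}\prod f^{D_i}/n!\ge n^{n/2}$ times. ∎

## 5. Arbitrarily many factors

Put
$$K=(\log\log n)^2,\qquad r=\lfloor ne^{-K}\rfloor,\qquad m=3r.$$
Call $\log f^\lambda$ the *entropy* of $\lambda$.

Twisting a factor by the sign character only permutes the multiplicities. So we assume that each given factor has $\lambda_1\ge\lambda_1'$. Write $\lambda=(n-k,\theta)$ and call $k$ its *level*. The factor is *low* if $1\le k\le r$, and *high* if $k>r$.

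For $j\le\min(k,\lambda_1)$ we have
$$\binom{\lambda_1}{j}\le f^\lambda\le\binom nkf^\theta\le n^k.\tag{7}$$
For the upper bound, choose the entries of a standard tableau that lie below the first row. For the lower bound, take a subdiagram consisting of the first row and $j$ further boxes. Begin its first row with $1,\dots,j$, and choose any $j$ of the remaining entries for the lower boxes.

By (7), a low factor has entropy at least $k(K-1)$. A high factor has entropy at least $r/2$. Indeed, if $\lambda_1\ge n/10$, use (7) with $j=r$. Otherwise all hooks are at most $n/5$, so $f^\lambda\ge(5/e)^n$.

The next lemma is Sellke's transfer argument, applied to unequal factors.

**Lemma 8.** A product of low factors of total level at least $m\log^3n$ contains every constituent of $\mathrm{Ind}_{S_{n-r}}^{S_n}1$.

*Proof.* For each factor $\lambda^i=(n-k_i,\theta^i)$, put $\hat\lambda^i=(m-k_i,\theta^i)\vdash m$. By (7), $f^{\hat\lambda^i}\ge2^{k_i}$.

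Let $\phi$ be the character of $\bigotimes\hat\lambda^i$. By (MS), $|\phi(g)|/\phi(1)\le m^{-2s}$ when $g$ moves $s$ points. At most $m^s$ elements move $s$ points, so $\sum_{g\ne1}|\phi(g)|<\phi(1)$. Hence $\phi$ covers.

Apply (S), adding the one-row partition $(n-m)$ to every factor. Then $\bigotimes\lambda^i$ contains $\xi+(n-m)$ for all $\xi\vdash m$. These include all partitions with first row at least $n-r$, which are the required constituents. ∎

High factors of small entropy can be merged almost without loss. Compare [KLT], which treats degrees below $(1+\delta)^n$.

**Lemma 9.** Let $\lambda,\mu\vdash n$, and suppose $E=\log(f^\lambda f^\mu)$ lies in $[r/2,\,2Kn]$. Then $\lambda\otimes\mu$ has a constituent of entropy at least $(1-O(K/\log n))E$.

*Proof.* Let $\lambda^{>a}$ be the partition left after deleting the first $a$ rows and columns of $\lambda$. Its hooks are at most $n/a$, because the diagonal hooks of $\lambda$ decrease and sum to $n$. If it has $k$ boxes, then
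$$f^\lambda\ge f^{\lambda^{>a}}\ge(ka/en)^k.\tag{8}$$

Take $t=\lfloor n^{1/10}\rfloor$, $k_1=|\lambda^{>t}|$ and $k_2=|\mu^{>t}|$. Since $E/\log n\ge n^{0.95}$, (8) gives $k_1,k_2=O(E/\log n)$. Put $\Delta=EK/\log n$. The subgroup
$$H=S_{n-k_1-k_2}\times S_{k_1}\times S_{k_2}$$
has index at most $\binom n{k_1}\binom n{k_2}=e^{O(\Delta)}$.

Next take $a=\lceil e^{5K}\rceil\le t$. By (8), the first $a$ rows and columns of $\lambda$ contain at least $n/2$ boxes. Choose a Young subdiagram $\beta$ of this region with $k_2$ boxes. A standard tableau of shape $\beta$ is determined by recording, for each entry, its row if that is at most $a$, and its column otherwise. So $f^\beta\le(2a)^{k_2}=e^{O(\Delta)}$.

By the branching rules, $\lambda|_H$ contains some $\alpha\boxtimes\lambda^{>t}\boxtimes\beta$ with $\alpha^{>t}$ empty. Similarly, $\mu|_H$ contains some $\tilde\alpha\boxtimes\tilde\beta\boxtimes\mu^{>t}$ with $\tilde\alpha^{>t}$ empty and $f^{\tilde\beta}=e^{O(\Delta)}$. Frobenius reciprocity gives
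$$f^\alpha f^{\tilde\alpha}f^{\lambda^{>t}}f^{\mu^{>t}}\ge e^{E-O(\Delta)}.$$

Every constituent $\sigma$ of $\lambda^{>t}\otimes\tilde\beta$ has $f^\sigma\ge f^{\lambda^{>t}}/f^{\tilde\beta}$, because $\sigma\otimes\tilde\beta$ contains $\lambda^{>t}$. The same reasoning applies to $\beta\otimes\mu^{>t}$.

By [BR], both $\alpha$ and $\tilde\alpha$ occur in a module with a basis of words on $2t$ letters, permuted up to sign. The endomorphism algebra of the tensor square of this module has dimension at most the number of orbits on quadruples of words, hence at most $(n+1)^{16t^4}=e^{O(\Delta)}$. So $\alpha\otimes\tilde\alpha$ has at most $e^{O(\Delta)}$ irreducible summands. One of them has degree at least $f^\alpha f^{\tilde\alpha}e^{-O(\Delta)}$.

Thus $(\lambda\otimes\mu)|_H$ has an irreducible constituent of degree at least $e^{E-O(\Delta)}$, and so does $\lambda\otimes\mu$. ∎

**Proposition 10.** If $\lambda^i\vdash n$ and $\prod f^{\lambda^i}\ge n^{(2+\varepsilon)n}$, then every irreducible occurs at least $n^{n/3}$ times in $\bigotimes\lambda^i$.

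*Proof.* Pass to a minimal subfamily satisfying the hypothesis. Then every factor is low or high, and the total entropy is at most $4n\log n$.

*Merging the high factors.* Whenever two of these factors have entropies below $Kn$ and within a factor 2 of each other, replace them by the constituent from Lemma 9. Repeat, allowing merged factors to be merged again.

A merger produces entropy at least $4/3$ times that of either input. So each original factor takes part in $O(K)$ mergers. The proportion of entropy lost is therefore $O(K^2/\log n)=o(1)$.

At the end, the factors of entropy below $Kn$ have total entropy at most $2Kn$. Discard them. There remain $O(\log n/K)$ irreducibles, and the entropy lost is $o(n\log n)$.

*Few low factors.* Suppose the low factors have total level below $m\log^3n$. By (7), their total entropy is at most $m\log^4n=o(n)$. Discard them and apply Proposition 7 with $\varepsilon/2$.

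*Many low factors.* Otherwise, set aside low factors of total level between $m\log^3n$ and $m\log^3n+r$. Their total entropy is $o(n)$. Let $U$ be their product, and let $R$ be the product of all other remaining factors. Put $n'=n-r$.

The module $\mathrm{Ind}_{S_{n'}}^{S_n}1$ has dimension at most $n^r$. By Lemma 8, it embeds in $n^r$ copies of $U$. So for every $\nu\vdash n$,
$$\langle U\otimes R,\nu\rangle_{S_n}\ge n^{-r}\langle R,\nu\rangle_{S_{n'}}.\tag{9}$$

Now restrict $R$ to $S_{n'}$. Each irreducible left by the merging has a constituent whose entropy is smaller by at most $r\log n$. The total loss here is $o(n)$.

The restriction of a low factor $(n-k,\theta)$ contains the skew module $(n-k,\theta)/(r)$. Since $\theta_1\le r$, this module is
$$\mathrm{Ind}_{S_k\times S_{n'-k}}^{S_{n'}}(\theta\boxtimes1).$$

Divide the low factors of $R$ into groups of total level at most $n'$, with all groups but one having total level at least $n/2$. The total level is $O(n\log n/K)$, so there are $O(\log n/K)$ groups.

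Within a group, consider the summand of the tensor product of these induced modules that is indexed by pairwise disjoint subsets. It is $S^D$, where the components of $D$ are the $\theta^i$ and one row of length $n'-\sum k_i$. Using $(n')_k\ge(n'/e)^k$ and (7),
$$f^D=(n')_{\sum k_i}\prod_i\frac{f^{\theta^i}}{k_i!}\ge\prod_ie^{-2k_i}f^{\lambda^i}\ge\prod_i(f^{\lambda^i})^{1-2/(K-1)}.$$

Altogether, $R|_{S_{n'}}$ contains a product of $O(\log n/K)$ diagram modules, of total dimension at least $n^{(2+\varepsilon-o(1))n}$. By Proposition 7, the right side of (9) is at least $n^{-r}(n')^{n'/2}\ge n^{n/3}$. ∎

## 6. Proofs of Theorem 1 and Corollary 2

**Parts (a) and (b).** Since $|G|=n^{(1-o(1))n}$, Propositions 10 and 7 prove these for $S_n$.

Let $G=A_n$. Pass to a minimal subfamily satisfying the degree hypothesis, and let $\chi_0$ be any irreducible character. It suffices to show that $\chi=\chi_0\chi_1\cdots\chi_l$ contains the trivial character.

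Choose irreducible characters $\tilde\chi_i$ of $S_n$ lying over the $\chi_i$, and let $\tilde\chi$ be their product. Then $\tilde\chi(1)=n^{O(n)}$. By Proposition 10 or 7, $\langle\tilde\chi,1\rangle_{A_n}\ge n^{n/3}$.

Suppose $s$ of the $\tilde\chi_i$ split on $A_n$. Their partitions are self-conjugate, hence high. So $s=O(n\log n/r)=n^{o(1)}$.

Let $X$ be the set of permutations with distinct odd cycle lengths. On $A_n\setminus X$ we have $\chi=2^{-s}\tilde\chi$. For $g\in X$, (LS) gives $|\tilde\chi_i(g)|\le\tilde\chi_i(1)^{o(1)}$. For a split factor we also have $|\chi_i(g)|\le|C_{S_n}(g)|^{1/2}\le n^{\sqrt n}$. So both $|\chi|$ and $|\tilde\chi|$ are at most $n^{o(n)}$ on $X$, and
$$\langle\chi,1\rangle_{A_n}\ge2^{-s}n^{n/3}-n^{o(n)}>0.$$

**Part (c).** Put $b=\lceil\sqrt n\rceil$, $a=\lceil\sqrt n/\log n\rceil$ and $d=ab+1=o(n)$. Choose $\lambda\vdash n$ inside a $b\times b$ square, and $\mu\vdash n$ inside an $a\times\lceil n/a\rceil$ rectangle. All their hooks are $O(\sqrt n\log n)$, so both have degree $n^{(1/2-o(1))n}$.

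We have $|\lambda\cap\mu|<d$ and $|\lambda\cap\mu'|<d$. So on $S_d$, the representation $\lambda$ shares no constituent with $\mu$ or $\mu'$. Any $\nu$ with $\nu_1\ge d$ occurs in $\mathrm{Ind}_{S_d}^{S_n}1$. For such $\nu$, the product $\lambda\otimes\mu\otimes\nu$ therefore contains neither the trivial nor the sign representation.

The same is then true of the following two products.

- The product $\lambda\otimes\mu\otimes(n-1,1)^{\otimes(n-d)}$, which has degree $n^{(2-o(1))n}$. Every constituent of the tensor power has first row at least $d$.
- The product $\lambda\otimes\mu\otimes(d,\theta)$, where $\theta\vdash n-d$ lies in the $b\times b$ square. It has degree $n^{(3/2-o(1))n}$.

These prove (c) for $S_n$. Restricting to $A_n$ and taking an irreducible constituent of each factor proves it for $A_n$. ∎

**Proof of Corollary 2.** Theorem 1 handles large alternating groups, and [LT] handles groups of Lie type. By the classification, finitely many simple groups remain. In each of them, $|\chi(g)|/\chi(1)$ is bounded away from 1 for nontrivial irreducible $\chi$ and $g\ne1$. So every product of sufficiently many nontrivial irreducible characters covers, and enlarging $C$ handles these groups.

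The second assertion follows from Theorem 1(a), because nontrivial irreducible characters of $A_n$ have degree at least $n-1$ for $n\ge6$. ∎

## References

- [AR] A. Abdesselam, V. Rivasseau, *Explicit fermionic tree expansions*, Lett. Math. Phys. 44 (1998).
- [BK] D. Brydges, T. Kennedy, *Mayer expansions and the Hamilton–Jacobi equation*, J. Stat. Phys. 48 (1987).
- [BR] A. Berele, A. Regev, *Hook Young diagrams with applications to combinatorics and to representations of Lie superalgebras*, Adv. Math. 64 (1987).
- [CHM] M. Christandl, A. Harrow, G. Mitchison, *Nonzero Kronecker coefficients and what they tell us about spectra*, Comm. Math. Phys. 270 (2007).
- [EL] P. Erdős, J. Lehner, *The distribution of the number of summands in the partitions of a positive integer*, Duke Math. J. 8 (1941).
- [FS] V. Féray, P. Śniady, *Asymptotics of characters of symmetric groups related to Stanley character formula*, Ann. of Math. 173 (2011).
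- [KLT] A. Kleshchev, M. Larsen, P. H. Tiep, *Level, rank, and tensor growth of representations of symmetric groups*, arXiv:2212.06256.
- [LaST] M. Larsen, A. Shalev, P. H. Tiep, *Representations and tensor product growth*, arXiv:2104.11716.
- [LiST] M. Liebeck, A. Shalev, P. H. Tiep, *McKay graphs for alternating and classical groups*, arXiv:2007.10530.
- [LS] M. Larsen, A. Shalev, *Characters of symmetric groups: sharp bounds and applications*, Invent. Math. 174 (2008).
- [LT] M. Larsen, P. H. Tiep, *Uniform character bounds for finite classical groups*, Ann. of Math. 200 (2024).
- [MS] T. Müller, J.-C. Schlage-Puchta, *Character theory of symmetric groups, subgroup growth of Fuchsian groups, and random walks*, Adv. Math. 213 (2007).
- [O] OpenAI, *A cyclic polytabloid proof of Saxl's conjecture*, preprint (2026). See also Z. Slonim, *The Saxl conjecture*, arXiv:2612.02906.
- [OS] K. Osterwalder, R. Schrader, *Euclidean Fermi fields and a Feynman–Kac formula for boson–fermion models*, Helv. Phys. Acta 46 (1973).
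- [Se] M. Sellke, *Covering $\mathsf{Irrep}(S_n)$ with tensor products and powers*, arXiv:2004.05283.
- [Sl] Z. Slonim, *Kronecker coefficients of large degree and Littlewood–Richardson inequalities*, arXiv:2611.11593.
- [Sz] G. Szegő, *Bemerkungen zu einem Satz von J. H. Grace über die Wurzeln algebraischer Gleichungen*, Math. Z. 13 (1922).
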